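\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1.2in]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Fact}[Theorem]{Fact}
\newtheorem{Question}[Theorem]{Question}
\newtheorem{Claim}[Theorem]{Claim}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\KK}{\mathcal K}
\newcommand{\CC}{\mathcal C}
\newcommand{\LL}{\mathcal L}
\newcommand{\YY}{\mathcal Y}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\stp}{stp}
\DeclareMathOperator{\dcl}{dcl}
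\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title{Algebraic relations between motions of the $n$-body problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all algebraic relations between generic solutions of the Newtonian $n$-body problem, in the plane and in space, for every $n\geq 3$ and all positive masses. Once a set of motions of measure zero is discarded, any finitely many motions, no two of which are similar, satisfy no polynomial relation beyond the classical conservation laws. The number of bodies and the masses may change from one motion to another.

In model-theoretic terms, when the masses are distinct the generic solutions on a very general level of the reduced problem form a set with no structure in $\mathrm{DCF}_0$, and two such levels are orthogonal unless they are similar. The proof degenerates the problem to free motion along an invariant hypersurface, and uses a non-archimedean bound on Poisson brackets to show that every correspondence respects this degeneration.
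\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Three lines of work meet in this paper, around one question: which polynomial identities can hold between several solutions of Newton's equations
$$\ddot q_i=\sum_{j\neq i} m_j\,\frac{q_j-q_i}{r_{ij}^3},\qquad r_{ij}=|q_i-q_j|,\qquad i=1,\dots,n\ ?$$

The oldest concerns one solution at a time. Bruns \cite{Bruns} showed that the classical integrals generate all the algebraic ones; see \cite{JT} for a complete proof. Later nonintegrability results rest on variational equations along particular solutions, following Ziglin \cite{Ziglin} and Morales and Ramis. They include the theorem of Tsygvintsev \cite{Tsy} for three bodies, and that of Maciejewski, Przybylska and Combot \cite{MPC} for $n$ bodies in the plane with fixed energy and angular momentum, not both zero. These results do not address relations between different solutions.

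The second is the model theory of differential fields, where such relations are the main object. One tries to show that the generic type of an equation is minimal and trivial, which reduces all relations to relations between two solutions, and then to find those. The last step is a separate problem, and its answer can be rich, as the $j$-function shows \cite{FS}. It has been carried out for instance for classes of order one equations \cite{HI}, for generic Painlev\'e equations \cite{NP} and for Fuchsian uniformizers \cite{CFN}. Jaoui proved triviality for mixing Anosov flows of dimension three \cite{J-Anosov}, and minimality and triviality for generic polynomial vector fields \cite{J-density}, where he raised the last step as a question.

The third is the work of Jaoui, Jimenez and Pillay \cite{JJP}, who look for ways to read the model theory of a vector field from linearization data. In \cite[Section 6]{JJP} they lift orthogonality to the constants from an invariant hypersurface, by means of its valuation. That method is our starting point. Our main hypersurface, however, carries free motion, which is as far as possible from being orthogonal to the constants, and we use it to control correspondences as well as first integrals.

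We now describe the results. We fix the centre of mass at the origin, and write $h$ for the energy and $c$ for the length of the angular momentum. The \emph{level} of a motion is the variety on which the energy and the angular momentum vector have the same values as on that motion. We call a motion \emph{generic} if it is Zariski dense in its level and $hc^2$ is transcendental over the field generated by the masses under consideration. Almost every real initial condition, with either sign of the energy, gives a generic motion. Two motions are \emph{similar} if, after renumbering the bodies, one is obtained from the other by a fixed orthogonal transformation and by multiplying lengths by a constant $\alpha$ and masses by $\alpha^3$. The main result is Theorem \ref{main}:

\medskip
\noindent\emph{Let $x_1(t),\dots,x_s(t)$ be generic motions of planar or spatial problems with at least three bodies and arbitrary positive masses. If no two of them are similar, then $(x_1(t),\dots,x_s(t))$ is Zariski dense in the product of their levels.}
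\medskip

The genericity hypothesis bears on each motion separately, and not on the tuple. So the theorem applies to the time translates of a single motion. It also shows that one mutual distance of a generic motion determines, among generic motions and up to similarity, the number of bodies, their masses and the whole motion. We do not treat the countably many algebraic values of $hc^2$, nor motions which are not Zariski dense in their level.

Section 3 is preparatory. We find the invariant distributions on every level with $c\neq0$, from the monodromy of nearly free motion in complex time, and deduce that the reduced generic type is minimal and trivial. Expanding around free motion is the idea of Bruns, and taking leading terms of invariants is in the spirit of \cite{Ziglin} and \cite{CD}.

Section 4 contains the main idea. We consider an algebraic correspondence between two $n$-body problems. When one side degenerates to free motion, the other could a priori degenerate in any of the many ways available to complex configurations. But the Poisson bracket of $r_{ij}$ with $\dot r_{ij}$ is a nonzero constant. Since the correspondence almost preserves the bracket, no distance on the other side can become small, and so that side is nearly free as well. It follows that the correspondence is a similarity to leading order.

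In Section 5 we use collisions in complex time to show that it is exactly a similarity. Section 6 gives the main theorem, its consequences, and two questions.

\section{Preliminaries}

Our reference for stability theory is \cite{Pillay-book}. We work in a saturated differentially closed field containing the field of germs of meromorphic functions at $0\in\C$. Types, independence, $\dcl$ and $\acl$ are over $\C$ unless we say otherwise. An irreducible complex variety $V$ with a vector field $\delta$ has a generic type, whose order is $\dim V$. We use three known results.

\begin{Fact}[{\cite[Theorem 1.3]{JM}}]\label{JM}
Let $b$ realize the generic type of $(V,\delta)$, with $\dim V>0$. Suppose that $b\in\acl(f)$ for every $f\in\acl(b)\setminus\C$. Then either $\tp(b)$ is minimal, or $(V,\delta)$ is a generically finite cover of a translation invariant vector field on an abelian variety.
\end{Fact}

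\begin{Fact}[Hrushovski--Sokolovi\'c, see {\cite[Section 5]{CFN}}]\label{HS}
A minimal type over $\C$ of order greater than one is trivial, and orthogonal to the constants.
\end{Fact}

\begin{Fact}[{\cite[Chapter 2, Section 5 and Chapter 7, Section 4]{Pillay-book}}]\label{stab}
(i) Pairwise independent realizations of trivial minimal types over $\C$ are independent.

(ii) If $\tp(a)$ is nonorthogonal to the constants, then some $f\in\dcl(a)\setminus\C$ has a type internal to the constants.
\end{Fact}

By an \emph{invariant distribution} on $(V,\delta)$ we mean a $\C(V)^\alg$-subspace of $\Der(\C(V)^\alg/\C)$ stable under $[\delta,\cdot\,]$. So distributions are allowed to be multivalued.

Let $Z$ be an irreducible hypersurface of a smooth variety $V$, and $z\neq 0$ a rational function vanishing on $Z$. The order along $Z$ defines an absolute value $|\cdot|$ on $\C(V)$. Any extension of it to $\C(V)^\alg$ comes from an embedding into Puiseux series in $z$ over the residue field $\C(Z)^\alg$. We write $\bar f$ for the residue of $f$. Differentiating these series term by term gives the following. If a polyvector field $\Lambda$ is regular at the generic point of $Z$ and its contraction with $dz$ is zero, then
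\begin{equation}\label{bound}
|\Lambda(f_1,\dots,f_k)|\leq |f_1|\cdots|f_k|\quad\text{for all } f_i\in\C(V)^\alg,
\end{equation}
and $\Lambda$ commutes with taking residues. We also use that the transcendence degree of an extension of valued fields bounds that of the residue extension.

\medskip
We now set up the $n$-body problem. Fix $n\geq3$, $d\in\{2,3\}$ and masses $m_i>0$. Positions and velocities are vectors $q_i,v_i\in\C^d$ with $\sum m_iq_i=\sum m_iv_i=0$, and the dot product is bilinear. For a pair $a=\{i,j\}$ put $q_a=q_{ij}=q_i-q_j$ and $v_a=v_{ij}=v_i-v_j$. As in \cite{MPC}, the distance $r_a$ is an extra coordinate. We write
$$r_a^2=q_a\cdot q_a,\quad s_a=q_a\cdot v_a,\quad w_a=v_a\cdot v_a,\quad \kappa_a=m_im_j,\quad \mu_a=\frac1{m_i}+\frac1{m_j},$$
$$T=\frac12\sum_i m_i\,v_i\cdot v_i=\frac{\sum_a\kappa_aw_a}{2\sum_i m_i},\quad U=\sum_a\frac{\kappa_a}{r_a},\quad H=T-U,\quad L=\sum_i m_i\,q_i\wedge v_i,\quad c^2=L\cdot L.$$
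Let $M$ be the variety of triples $(q,r,v)$ such that no $r_a$ vanishes, the $q_i$ and $v_i$ together span $\C^d$, and the inertia form $\sum m_i\,\xi q_i\cdot\eta q_i$ on $\mathfrak{so}(d)$ is nondegenerate. It carries the symplectic form $\omega=\sum m_i\,dq_i\wedge dv_i$. We put $X_F=\{\cdot,F\}$. Newton's equations are given by $\delta=X_H$, and free motion by $\partial=X_T$.

Let $S$ generate the scaling $(q,r,v)\mapsto(\sigma^2q,\sigma^2r,\sigma^{-1}v)$, and let $\theta=i_S\omega$. Then
$$d\theta=\omega,\qquad [S,\delta]=-3\delta,\qquad SH=-2H,\qquad SL=L,\qquad \theta(X_F)=-SF.$$

The group $O(d,\C)$ acts freely on $M$ with closed orbits. The \emph{reduced phase space} $X$ is the quotient, and $\pi:M\to X$ is the projection. The field $K=\C(X)$ is generated by the $r_a$ and the inner products of the vectors $q_i,v_i$. The bracket, $\delta$, $\partial$ and $S$ descend to $X$, and the kernel of the Poisson bivector at the generic point of $X$ is spanned by $dc$.

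For $h\in\C$ and $\ell$ with $\ell\cdot\ell\neq0$, the \emph{level} $Y=Y_{h,\ell}$ is the subvariety $H=h$, $L=\ell$ of $M$, and $\pi(Y)$ is the \emph{reduced level}. Their dimensions are $N+1$ and $N$, where
$$N=4n-7\ \text{ if } d=2,\qquad N=6n-11\ \text{ if } d=3.$$
So $N\geq5$. The level is irreducible, and remains so if $U$ is multiplied by any constant, zero included. Indeed the variety of pairs $(q,r)$ is irreducible, because the $r_a^2$ are multiplicatively independent modulo squares. Over each of its points, $L=\ell$ is an affine space of dimension at least $3$ on which the quadratic part of $T$ is nondegenerate, so the energy equation defines an irreducible quadric.

We record some brackets, all obtained by direct computation. Put $A_a=s_a/w_a$ and $B_a=r_a^2/w_a$. Then
\begin{equation}\label{pair}
\{r_a,\delta r_a\}=\mu_a,\qquad \{A_a,B_a\}=\frac{4\mu_a}{w_a}(A_a^2-B_a),\qquad \partial A_a\,SB_a-\partial B_a\,SA_a=-6(A_a^2-B_a).
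\end{equation}
Functions attached to disjoint pairs commute, while for distinct $i,j,k$,
\begin{equation}\label{cross}
\{r_{ij}^2,s_{ik}\}=\frac{r_{ij}^2+r_{ik}^2-r_{jk}^2}{m_i},\qquad \{s_{ij},s_{ik}\}=\frac{v_{ij}\cdot q_{ik}-q_{ij}\cdot v_{ik}}{m_i}.
\end{equation}
In particular every inner product is a linear combination of the $r_a^2$, $s_a$, $w_a$ and $\{s_a,s_b\}$.

\begin{Lemma}\label{indep}
The $w_a$ are linearly independent over $\C$, and so are the $r_a^2$. Neither $w_a$ nor $\sum_a\kappa_aw_a^2/\mu_a$ is algebraic over $\C(T,c)$.
\end{Lemma}

\begin{proof}
Take planar velocities, with isotropic coordinates in which $w_{jk}=(y_j-y_k)(\tilde y_j-\tilde y_k)$. If all the $y_j$ but $y_i$ are equal, then the $n-1$ numbers $w_{ik}$ take arbitrary values and the other $w_a$ vanish. This gives the first statement, and shows that the two functions are not constant multiples of $T$ and $T^2$ respectively. They are homogeneous functions of the velocities, and $c$ is transcendental over $\C(v)$, so the second statement follows.
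\end{proof}

\section{Lifting minimality from free motion}

\subsection{Return maps along an invariant hypersurface}
Let $\eps:\YY\to\A^1$ be a smooth morphism, with $\YY$ and $Y_0=\eps^{-1}(0)$ irreducible. Let $D$ be a vector field on $\YY$ with $D\eps=0$.

\begin{Definition}
A return map at $x\in Y_0$ is a germ $\Phi$ of automorphism of $(\YY,x)$ which is obtained by following the flow of $D$ along a fixed path in complex time, and which is the identity on $Y_0$. A germ of vector field $\xi$ on $Y_0$ is a leading term of $\Phi$ if for some $k\geq1$ we have $\Phi^*g=g+\eps^k\xi(g)+O(\eps^{k+1})$ for all germs $g$. The Melnikov algebra at $x$ is the complex Lie algebra generated by the leading terms of all return maps.
\end{Definition}

These leading terms are versions of the higher order Poincar\'e--Pontryagin--Melnikov functions \cite{Gavrilov}.

\begin{Proposition}\label{special}
Suppose that $(\YY,D)$ has an invariant distribution of rank $s$ tangent to the fibres of $\eps$. Then for $x$ in a dense Zariski open subset of $Y_0$, some $s$-dimensional subspace of $T_xY_0$ is stable under the linear part of every element of the Melnikov algebra which vanishes at $x$.
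\end{Proposition}

\begin{proof}
The distribution is a $\C(\YY)^\alg$-point of the Grassmann bundle of $s$-planes tangent to the fibres. Its locus $\ZZ$ is irreducible, proper and generically finite over $\YY$, and invariant under the lifted flow. The fibre $\ZZ_0$ over $\eps=0$ maps onto $Y_0$ and has the same dimension. So for general $x$ the fibre $\ZZ_x$ is finite and nonempty.

A return map $\Phi$ with leading term $\xi$ of order $k$ lifts to a return map of the Grassmann bundle. This lift preserves $\ZZ$, and its leading term is the lift of $\xi$. If a germ $g$ vanishes on $\ZZ$, then so does $\eps^{-k}(\Phi^*g-g)$, because $\ZZ\setminus\ZZ_0$ is dense in $\ZZ$. So the lift of $\xi$ preserves the ideal of $\ZZ_0$, and the same follows for every element of the Melnikov algebra. If such an element vanishes at $x$, its flow preserves the finite set $\ZZ_x$, hence fixes each of its points.
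\end{proof}

\subsection{Nearly free motion}
Fix a level $Y=Y_{h,\ell}$. We apply the above to
$$\YY:\quad T-\eps U=\eps^2h,\quad L=\ell,\qquad D=X_{T-\eps U},$$
inside $M\times\A^1$, keeping only the points where $\eps$ is smooth. For $\eps\neq0$ the map $(q,r,v)\mapsto(\eps q,\eps r,v/\eps)$ identifies the fibre with $Y$, and $D$ with $\eps^2\delta$. On $Y_0$ the motion is free, and the squared distances at time $t$ are
$$\rho_a(t)=r_a^2+2s_at+w_at^2.$$
Call $x\in Y_0$ \emph{good} if, for all distinct $i,j,k$:
\begin{itemize}
\item[(G1)] $w_{ij}\neq0$, $m_iw_{ik}+m_jw_{jk}\neq0$, the vectors $v_{ij},v_{jk}$ span a nondegenerate plane, and all the velocities span a space of dimension $\min(d,n-1)$;
\item[(G2)] the polynomials $\rho_a$ have altogether $n(n-1)$ distinct roots;
\item[(G3)] if $d=3$, the vectors $q_{ij},v_{ij},v_{jk}$ are linearly independent.
\end{itemize}

\begin{Lemma}
The good points form a dense Zariski open subset of $Y_0$.
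\end{Lemma}

\begin{proof}
Each condition in (G1) holds at a general point of the irreducible quadric $T=0$. For the first two, use Lemma \ref{indep}. For the third, take planar velocities and note that the indefinite form $v_{ij}\wedge v_{jk}$ is not a multiple of $T$. For the last, note that a $3\times3$ determinant is irreducible. For general $v$ on the quadric and general $q$, we also have (G3), $L\cdot L\neq0$, and the conditions defining $M$. We have (G2) too, since for planar data the roots of $\rho_a$ are, up to sign, the quotients of the two isotropic coordinates of $q_a$ by those of $v_a$. All these conditions are preserved by dilations of $q$ and by $O(d,\C)$, which we use to obtain $L=\ell$. Finally, (G1) makes $\partial$ and the infinitesimal rotations independent. So $dT$ and $dL$ are independent, and $\eps$ is smooth at our point.
\end{proof}

Fix a good point $x$, and branches $f_a=w_a^{-1/2}$ near $x$. For distinct $i,j,k$, let $e\neq0$ be a vector orthogonal to $v_{ij}$, isotropic if $d=3$, depending holomorphically on $v_{ij}$. Put
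$$u_{ijk}=\frac{q_{ij}\cdot e}{f_{jk}^3\,(v_{jk}\cdot e)}.$$
When $d=3$ there are two lines of such vectors $e$, giving two functions $u^\pm_{ijk}$. When $d=2$ we put $u^+=u^-$. These functions are holomorphic and nonzero at $x$ by (G1) and (G2). If $d=3$ then $u^+(x)\neq u^-(x)$ by (G3). Let $\Sigma$ be the finite set of all these functions. Each is killed by $\partial$, by $S$ and by the infinitesimal rotations. In particular $X_u$ is tangent to $Y_0$.

\begin{Lemma}\label{melnikov}
For each $u\in\Sigma$, the Melnikov algebra at $x$ contains a vector field which vanishes at $x$ and has linear part $du\otimes X_u$.
\end{Lemma}

\begin{proof}
We compute in $M\times\A^1$ and restrict to $\YY$ afterwards. The free trajectory of $x$ is the curve $\Gamma$ with equations $r_a^2=\rho_a(t)$, from which we remove the finitely many points not in $\YY$. By (G2) it is connected. It has one point at infinity for each vector of signs $\sigma=(\sigma_a)$, at which $1/r_a\sim\sigma_af_a/t$. Every loop in $\Gamma$ based at $x$ gives a return map $\Phi$.

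Let $U_t$ be the potential composed with the free flow up to a given point of $\Gamma$, viewed as a function of the initial condition, and let $P(t)=\int_0^tU_{t'}\,dt'$. After factoring out the free flow, the motion is generated by the time dependent Hamiltonian $-\eps U_t$. Integrating to second order gives, with $\ad F=\{F,\cdot\}$,
$$\Phi^*=\exp\ad\Big(\eps\oint dP+\frac{\eps^2}2\oint\{P,dP\}\Big)+O(\eps^3).$$
A primitive of $1/r_a$ along free motion is $f_a\log(r_a/f_a+s_a)$. Moreover $(r_a/f_a+s_a)(r_a/f_a-s_a)$ is the first integral $\Delta_a=r_a^2w_a-s_a^2$. So, along a path going to the point at infinity $\sigma$,
$$P(t)=F_\sigma\log t+G_\sigma+O(1/t),\qquad F_\sigma=\sum_a\sigma_a\kappa_af_a,\qquad G_\sigma=G-\frac12\sum_a\sigma_a\kappa_af_a\log\Delta_a+g_\sigma.$$
Here $G$ does not depend on $\sigma$, and $g_\sigma$ depends only on the velocities, so it commutes with $F_\sigma$.

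Take the loop which follows this path up to a large time $t_1$, goes once around the circle of radius $|t_1|$, and comes back. The circle contributes $2\pi\mathrm i\{G_\sigma,F_\sigma\}+o(1)$ to $\oint\{P,dP\}$. On the way back $P$ has increased by $2\pi\mathrm iF_\sigma$, so the two other parts together contribute $-2\pi\mathrm i\{F_\sigma,P(t_1)\}$, which has the same limit. The return map $\Phi_\sigma$ does not depend on $t_1$, whence
$$\Phi_\sigma^*=\exp\big(2\pi\mathrm i\ad(\eps F_\sigma+\eps^2\{G_\sigma,F_\sigma\})\big)+O(\eps^3).$$

Taking linear combinations over $\sigma$, we see that each $X_{f_a}$ is in the Melnikov algebra. Now let $a=\{i,j\}$ and $b=\{j,k\}$, and form the product of the maps $\Phi_\sigma^{\sigma_a\sigma_b}$ in any order. The $F_\sigma$ commute and $\sum_\sigma\sigma_a\sigma_bF_\sigma=0$. So this product has a leading term of order $2$, whose Hamiltonian is proportional to $\sum_\sigma\sigma_a\sigma_b\{G_\sigma,F_\sigma\}$. Up to a nonzero constant, this sum is
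$$f_a\{\log\Delta_a,f_b\}+f_b\{\log\Delta_b,f_a\}.$$
The second term commutes with $f_b$, since $\Delta_b$ and $f_a$ do. Write $u^\pm=u^\pm_{ijk}$. Then $\Delta_a$ is $u^+u^-$ times a function of the velocities, and $\{u^\pm,f_b\}=1/m_j$. So the first term is $f_a(1/u^++1/u^-)/m_j$. By taking repeated brackets with $f_b$, we find in the Melnikov algebra the Hamiltonian vector fields of
$$f_a\big(\varphi(u^+)+\varphi(u^-)\big)\quad\text{for all }\varphi\in y^{-2}\C[y^{-1}].$$
The $2$-jets of $\varphi$ at one or two nonzero points can be prescribed freely. So we can give this Hamiltonian the $2$-jet $\frac12(u-u(x))^2$ at $x$, for $u=u^+$ or $u=u^-$.
\end{proof}

Let $R=X_{L\cdot\ell}$ be the infinitesimal rotation about $\ell$. On $\YY$ we have $\theta(R)=-\ell\cdot\ell\neq0$.

\begin{Lemma}\label{linear}
A subspace of $T_xY_0$ stable under all the $du\otimes X_u$, for $u\in\Sigma$, has dimension at most $2$ or at least $N$.
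\end{Lemma}

\begin{proof}
With the same $e$ on both sides we have $v_{ik}\cdot e=v_{jk}\cdot e$, so
\begin{equation}\label{ratio}
u_{jik}/u_{ijk}=-(f_{jk}/f_{ik})^3.
\end{equation}

We first show that the common kernel of the $du$ in $T_xM$ is spanned by $\partial$, $S$ and the infinitesimal rotations. By \eqref{ratio}, a vector in this kernel changes all the $\log w_a$ at the same rate. After subtracting a multiple of $S$, it fixes the Gram matrix of the velocities. These have maximal rank, so after subtracting a rotation it fixes the velocities. It then moves each $q_a$ by a multiple of $v_a$. The multiples are all equal, because $v_{ij}$ and $v_{jk}$ are independent. So what remains is a multiple of $\partial$.

Taking symplectic orthogonals, the $X_u$ span the hyperplane $\ker\theta$ of $T_xY_0$, which has dimension $N$. Also $SL=\ell$, while rotations move $L$ orthogonally to $\ell$. So the common kernel of the $du$ in $T_xY_0$ is the plane spanned by $\partial$ and $R$.

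Join $u$ and $u'$ if $\{u,u'\}(x)\neq0$. We claim that this graph on $\Sigma$ is connected. Let $u$ have first two indices $i,j$. Up to a nonzero factor, $X_u$ moves $v_i$ by $e/m_i$ and $v_j$ by $-e/m_j$, and fixes the other velocities. So it fixes $w_{ij}$, it moves $w_{il}$ for every third index $l$, and it moves $\log(w_{il}/w_{jl})$ at the rate
$$2(v_{jl}\cdot e)\Big(\frac1{m_iw_{il}}+\frac1{m_jw_{jl}}\Big)\neq0.$$
By \eqref{ratio}, $u$ is joined to $u_{ijl}$ or to $u_{jil}$, for either choice of the vector defining them. In particular these two are joined to each other. So all the functions with first indices $\{i,j\}$ are connected. As $X_u$ moves $w_{ij}/w_{il}$, the function $u$ is also joined to $u_{jli}$ or to $u_{lji}$. The claim follows.

Now if a stable subspace is not killed by some $du$, it contains $X_u$. By connectedness it contains all the $X_{u'}$.
\end{proof}

\subsection{Invariant distributions and generic types}
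The restriction of $\theta$ to $Y$ is invariant, since its Lie derivative along $\delta$ is $3\,dH$.

\begin{Proposition}\label{distributions}
Every invariant distribution $W$ on $Y$ is contained in $\langle\delta,R\rangle$ or contains $\ker\theta$.
\end{Proposition}

\begin{proof}
Spread $W$ out over $\eps\neq0$. By Proposition \ref{special} and Lemmas \ref{melnikov} and \ref{linear}, its rank is at most $2$ or at least $N$. This holds for every invariant distribution, and $N\geq5$. In the first case $W+\langle\delta,R\rangle$ has rank at most $4$, hence $2$. In the second, $W\cap\ker\theta$ has rank at least $N-1$, hence $N$.
\end{proof}

\begin{Corollary}\label{level}
(i) If $f\in\C(Y)^\alg\setminus\C$, then $\C(\pi(Y))$ is contained in the algebraic closure of the differential field $\C\langle f\rangle$. In particular $\C\langle f\rangle$ has transcendence degree at least $N$, and $\delta f\neq0$.

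(ii) The only invariant distributions on $\pi(Y)$ are $0$, $\langle\delta\rangle$ and the whole tangent space.
\end{Corollary}

\begin{proof}
(i) The derivations killing $F=\C\langle f\rangle$ form a proper invariant distribution $W$, closed under brackets. The hyperplane $\ker\theta$ is not closed under brackets, because $d\theta$ has rank $N-1\geq4$ on $Y$. So $W\subseteq\langle\delta,R\rangle$, and $F$ has transcendence degree at least $N-1$. As $f$ was arbitrary, the field of constants of $\C(Y)^\alg$ is $\C$. Since $\delta$ and $R$ commute, $W$ is then spanned by constant combinations of $\delta$ and $R$.

Suppose that $\delta+aR\in W$ with $a\in\C$. Then $a\neq0$, and $F$ is stable under $R$ with field of $R$-constants $\C$. So $F$ is linearly disjoint over $\C$ from the field of $R$-constants $\C(\pi(Y))$, and has transcendence degree at most $1$. This is a contradiction. Hence $W\subseteq\langle R\rangle$, which gives (i).

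(ii) The inverse image on $Y$ of such a distribution contains $R$, and $\theta(R)\neq0$.
\end{proof}

\begin{Remark}\label{lefschetz}
The corollary also holds for levels defined over an algebraically closed extension of $\C$ of finite transcendence degree, because such a field is isomorphic to $\C$ over the field generated by the masses.
\end{Remark}

The fibration $\pi:Y\to\pi(Y)$ is of the kind studied in \cite{JJP}. Two solutions with the same image differ by a constant orthogonal transformation, so its fibres are internal to the constants.

\begin{Proposition}\label{types}
Let $y$ realize the generic type of $Y$.
\begin{itemize}
\item[(i)] $\tp(\pi(y))$ is minimal and trivial.
\item[(ii)] $\tp(y)$ is orthogonal to the constants.
\item[(iii)] If $\pi(y)$ is independent from a set $F$, then so is $y$.
\end{itemize}
\end{Proposition}

\begin{proof}
By Corollary \ref{level}(i), Fact \ref{JM} applies to $\pi(Y)$. A cover of a translation invariant vector field has invariant distributions of every rank, which Corollary \ref{level}(ii) excludes. So (i) follows from Fact \ref{HS}. If (ii) failed, Fact \ref{stab}(ii) and Corollary \ref{level}(i) would make $\tp(\pi(y))$ almost internal to the constants, contradicting Fact \ref{HS}.

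For (iii) we argue as in \cite[Section 3]{JJP}. The canonical base $e$ of $\stp(y/F)$ is definable over a finite Morley sequence $y_1,\dots,y_k$ of that type. The tuple of the $\pi(y_i)$ is independent from $F$, hence from $e$. Over this tuple the $y_i$ have strong types internal to the constants. So $\tp(e)$ is almost internal to the constants. By (ii), $y$ is independent from $e$, hence from $F$.
\end{proof}

\section{Correspondences and the Poisson bracket}

Consider two problems, with data $(n,d,m)$ and $(n',d',m')$. From now on a prime always refers to the second problem.

\begin{Definition}
Suppose that $n=n'$, $d=d'$ and that, after renumbering the bodies, $m_i'=\alpha^3m_i$ for some $\alpha\in\C^*$ and all $i$. The isomorphism $(X,\delta)\to(X',\delta')$ induced by $(q,r,v)\mapsto(\alpha q,\alpha r,\alpha v)$ is called a similarity.
\end{Definition}

\begin{Theorem}\label{rigidity}
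Let $Z\subset X\times X'$ be an irreducible closed subvariety, invariant under $\delta\times\delta'$, which is dominant and generically finite over both factors. Then $Z$ is the graph of a similarity.
\end{Theorem}

The proof takes up this section and the next. By symmetry we assume that $n\geq n'$. The differential field $(\KK,\delta)=\C(Z)^\alg$ is an algebraic closure of both $K$ and $K'$. So it carries two brackets $\{\,,\}$ and $\{\,,\}'$, with bivectors $\Pi$ and $\Pi'$, and two derivations $S$ and $S'$. By Corollary \ref{level} and Remark \ref{lefschetz}, its field of constants is
$$\CC=\C(H,c)^\alg=\C(H',c')^\alg.$$
Put $\zeta=Hc^2$. A general fibre of $\zeta$ on $X$ is swept out by the scalings of one reduced level, so it is irreducible. Hence $\C(\zeta)$ is algebraically closed in $K$.

\subsection{Comparing the two brackets}
Let $\mathcal T=\Der(\KK/\C)$ and $\mathcal T_0=\Der(\KK/\CC)$. By Corollary \ref{level}(ii), the only subspaces of $\mathcal T_0$ stable under $[\delta,\cdot\,]$ are $0$, $\KK\delta$ and $\mathcal T_0$.

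\begin{Lemma}\label{symmetries}
If $\eta\in\mathcal T$ and $[\delta,\eta]\in\KK\delta$, then $\eta\in\CC S+\KK\delta$.
\end{Lemma}

\begin{proof}
The element $\eta(c)$ is a constant. After subtracting an element of $\CC S$ we may assume that it is zero. Then $\eta=\Pi(\gamma)$ for a $1$-form $\gamma$, whose Lie derivative along $\delta$ is a combination of $dH$ and $dc$. So the kernel of $\gamma$ on $\mathcal T_0$ is stable. It has codimension at most one, hence it is all of $\mathcal T_0$. Thus $\gamma$ is a combination of $dH$ and $dc$, and $\eta\in\KK\delta$.
\end{proof}

\begin{Proposition}\label{compare}
There are a nonzero $\lambda\in\C(\zeta)^\alg$ and $\beta\in\CC$ such that for all $f,g\in\KK$,
\begin{equation}\label{brackets}
\{f,g\}'=\lambda\big(\{f,g\}+\beta(\delta f\,Sg-\delta g\,Sf)\big)\qquad\text{and}\qquad\{f,c'\}=-\beta c'\,\delta f.
\end{equation}
\end{Proposition}

\begin{proof}
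By Lemma \ref{symmetries}, $S'=aS+b\delta$ with $a\in\CC$. Taking the bracket with $\delta$ gives $\delta b=3(1-a)$. By Corollary \ref{level}(i), this forces $b\in\CC$ and $a=1$.

The contraction of $\Pi$ or $\Pi'$ with the differential of a constant is a multiple of $\delta$. So their images in $\bigwedge^2(\mathcal T/\KK\delta)$ lie in $\bigwedge^2(\mathcal T_0/\KK\delta)$. These images are nonzero and $\delta$-invariant. The differential module $\mathcal T_0/\KK\delta$ is irreducible, so by Schur's lemma the second image is $\lambda$ times the first, for some $\lambda\in\CC^*$. Both have weight $-1$ for $S$, because $S'=S+b\delta$. Hence $S\lambda=0$, that is, $\lambda\in\C(\zeta)^\alg$.

We now have $\lambda^{-1}\Pi'-\Pi=\delta\wedge\eta$, with $[\delta,\eta]\in\KK\delta$ by invariance. Lemma \ref{symmetries} gives the first formula. The second follows from $\{f,c'\}'=0$ and $Sc'=S'c'=c'$.
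\end{proof}

We will show that the algebraic function $\lambda$ of $\zeta$ has no zero, by looking at one invariant hypersurface for each value of $\zeta$.

\subsection{Finite values of $\zeta$}

\begin{Proposition}\label{finite}
The function $\lambda$ has no zero above any $\zeta_0\in\C$.
\end{Proposition}

\begin{proof}
Suppose that it has one. Take the absolute value of the invariant hypersurface $\zeta=\zeta_0$, $c\neq0$ of $X$. As $\C(\zeta)$ is algebraically closed in $K$, it has an extension to $\KK$ with $|\lambda|<1$. The residue field $\bar\KK$ is the algebraic closure of the function field of a reduced level over $\bar\CC=\C(c)^\alg$. Both $\KK/\CC$ and $\bar\KK/\bar\CC$ have transcendence degree $N$. So for every intermediate field $F$, the extensions $F/\CC$ and $\bar F/\bar\CC$ have the same transcendence degree.

Consider the trivector $\delta\wedge\Pi'=\lambda\,\delta\wedge\Pi$, that is,
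$$[f_1,f_2,f_3]=\delta f_1\{f_2,f_3\}'+\delta f_2\{f_3,f_1\}'+\delta f_3\{f_1,f_2\}'.$$
It vanishes when one argument lies in $\CC$. By \eqref{bound}, $|[f_1,f_2,f_3]|\leq|\lambda||f_1||f_2||f_3|$.

Fix a pair $b$ of bodies of the second problem. Let $g\in K'$ be the squared distance from their centre of mass to a third body. For the second bracket, $g$ commutes with $r_b'$, $s_b'$, $w_b'$ and $U'$. Since $g\notin\CC$, some $G\in\CC(g)$ has $|G|=1$ and $\bar G\notin\bar\CC$. Then $|\delta G|=1$ by Corollary \ref{level}(i). If $f_1$ and $f_2$ commute with $g$, the chain rule gives
$$[f_1,f_2,G]=\delta G\,\{f_1,f_2\}'.$$
Applying this to $\{r_b',\delta r_b'\}'=\mu_b'$, we get $1\leq|\lambda||r_b'|^2$. This holds for every $b$, so $|U'|<1$.

Keep one pair $b$ and its function $G$, and define a $\CC$-linear derivation of $\KK$ by
$$\delta_1f=\delta f+[f,U',G]/\delta G.$$
It induces the same derivation of $\bar\KK$ as $\delta$ does. On $r_b'$, $s_b'$ and $w_b'$ it agrees with free motion $\{\cdot,T'\}'$, so it preserves $F=\CC(r_b',s_b',w_b')$. Therefore $\bar F$ is a differential subfield of $\bar\KK$, of transcendence degree $1$, $2$ or $3$ over $\bar\CC$. This contradicts Corollary \ref{level}(i).
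\end{proof}

\subsection{The hypersurface of free motion}\label{free}
Let $\LL=\KK(\eps)^\alg$, where $\eps$ is a new indeterminate killed by $\delta$, by $S$ and by both brackets. In both problems replace the variables $(q,r,v)$ by $(q/\eps,r/\eps,\eps v)$, which preserves the formulas for the brackets. Until the end of Section 5, all notation, including $K$ and $K'$, refers to the new variables. Thus $\LL=K(\eps)^\alg=K'(\eps)^\alg$, and
$$D:=\eps^2\delta=\{\cdot,T-\eps U\}=\{\cdot,T'-\eps U'\}',\qquad \zeta=\eps^{-2}(T-\eps U)c^2.$$
We write $\beta$ for the former $\beta/\eps^2$, so that \eqref{brackets} holds with $D$ in place of $\delta$.

Take any extension to $\LL$ of the $\eps$-adic absolute value of $K(\eps)$. It expands the elements of $\LL$ as Puiseux series in $\eps$ over $K^\alg$. The first bracket, $S$ and $\partial=\{\cdot,T\}$ act coefficientwise. The field $\CC(\eps)^\alg$ has residue field $\C(T,c)^\alg$. We have $|\zeta|>1$, and every place of $\C(\zeta)^\alg$ above $\zeta=\infty$ is induced by one of these extensions.

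\begin{Proposition}\label{leading}
Suppose that $|\lambda|\leq1$. Then $n=n'$, $d=d'$ and $|\beta|<1$. Moreover, after renumbering the bodies, there is $\alpha\in\C^*$ such that
$$\bar\lambda=\alpha^{-5},\qquad m_i'=\alpha^3m_i,\qquad \bar r_a'=\alpha r_a\qquad\text{for all } i \text{ and } a.$$
\end{Proposition}

\begin{proof}
Note that $\bar\lambda\in\C$. The second formula of \eqref{brackets} with $f=r_a$, together with \eqref{bound}, gives $|\beta|\leq1$. So $|\{f,g\}'|\leq|f||g|$ for all $f,g$. From $\{r_b',Dr_b'\}'=\mu_b'$ we obtain the key inequality
$$|r_b'|\geq1\quad\text{for every pair } b.$$
Hence $|U'|\leq1$, and the free motion of the second problem satisfies
\begin{equation}\label{close}
\partial':=\{\cdot,T'\}'=\partial-\eps\big(\{\cdot,U\}-\{\cdot,U'\}'\big).
\end{equation}
In particular $\partial'$ induces $\partial$ on the residue field $K^\alg$.

Let $E$ be the kernel of $\partial$ on $K^\alg$, and let $t=A_{12}$, so that $\partial t=1$. Free trajectories are algebraic, so $K^\alg=E(t)^\alg$. For $f\in E$, the derivation $\{f,\cdot\}$ commutes with $\partial$, so it preserves $E$ and $E(t)$. Put $V=U-\bar\lambda\bar U'$.

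\begin{Claim}
For every $f\in E$ we have $\{f,V\}\in\partial(K^\alg)$.
\end{Claim}

\begin{proof}[Proof of the claim]
The kernel of $\partial'$ on $\LL$ is an algebraically closed field over which $\LL$ has transcendence degree one. Its residue field is contained in $E$, and so equals $E$. Choose $F$ with $\partial'F=0$ and $\bar F=f$, and let $F_1$ be the coefficient of $\eps$ in $F$. By \eqref{close} and \eqref{brackets},
$$\partial F_1=\{f,U\}-\bar\lambda\{f,\bar U'\}+\bar\lambda\bar\beta\,Sf\,\partial\bar U'.$$
As $\bar\beta$ and $Sf$ lie in $E$, the last term is itself a derivative.
\end{proof}

The $r_a^2$ are squarefree quadratic polynomials in $E[t]$, no two of which are proportional. If $|r_b'|=1$, then $\bar r_b'^2$ is killed by $\partial^3$, so it is a polynomial in $E[t]$ of degree at most $2$. If $|r'_b|>1$, the pair $b$ does not contribute to $\bar U'$. So $V$ lies in an extension of $E(t)$ generated by square roots, and we decompose it under the Galois group. Let $I_a$ be the set of pairs $b$ such that $|r_b'|=1$ and $\bar r_b'/r_a\in E$. With $f_a=w_a^{-1/2}$ as before, the component of $V$ for the character of $r_a$ is
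$$V_a=g_a\frac{\partial y_a}{y_a},\qquad\text{where}\quad y_a=r_a/f_a+s_a,\quad g_a=f_a\Big(\kappa_a-\bar\lambda\sum_{b\in I_a}\kappa_b'\frac{r_a}{\bar r_b'}\Big)\in E.$$
Taking traces and projecting, we see that the claim holds for each $V_a$. Now
$$\{f,V_a\}=\{f,g_a\}\frac{\partial y_a}{y_a}+\partial\Big(g_a\frac{\{f,y_a\}}{y_a}\Big),$$
and $dy_a/y_a$ is not exact on any algebraic curve over $E$. So $g_a$ commutes with all of $E$. Thus $X_{g_a}$ is a multiple of $X_T$, which means that $g_a\in\C(T,c)^\alg$.

By Lemma \ref{indep}, $f_a$ is transcendental over this field. Therefore $\bar\lambda\neq0$ and $I_a\neq\emptyset$. The sets $I_a$ are disjoint and $n\geq n'$, so $n=n'$ and each $I_a$ has a single element. Comparing the dimensions of $X$ and $X'$ gives $d=d'$. Index the pairs of the second problem through this bijection, and write $\bar r_a'=\alpha_ar_a$ with $\alpha_a\in E$.

Applying $\partial$ twice to $\bar r_a'^2$ gives $\bar s_a'=\alpha_a^2s_a$ and $\bar w_a'=\alpha_a^2w_a$. So $A_a'$ and $B_a'$ have residues $A_a$ and $B_a$. We compute the residue of $\{A_a',B_a'\}'$ by \eqref{pair} and by \eqref{brackets}. Together with the definition of $g_a$, this gives
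$$4\mu_a'(f_a/\alpha_a)^2=\bar\lambda(4\mu_af_a^2-6\bar\beta),\qquad \bar\lambda\kappa_a'(f_a/\alpha_a)=\kappa_af_a-g_a.$$
Eliminating $f_a/\alpha_a$ leaves a polynomial identity in $f_a$ over $\C(T,c)^\alg$. Its linear term gives $g_a=0$, and then its constant term gives $\bar\beta=0$. In particular $\alpha_a=\bar\lambda\kappa_a'/\kappa_a\in\C^*$.

The residue of $\{r_a'^2,s_b'\}'$ is now $\bar\lambda\alpha_a^2\alpha_b^2\{r_a^2,s_b\}$. Compare this with \eqref{cross}, using the linear independence of the squared distances. We find that our bijection takes adjacent edges of the complete graph to adjacent edges and triangles to triangles, and that $\alpha_a^2$ does not depend on $a$. By counting, the inverse bijection also preserves adjacency and triangles. The stars of vertices are the maximal sets of pairwise adjacent edges containing no triangle. So the bijection comes from a renumbering of the bodies. The same comparison then gives $m_i'=m_i/(\bar\lambda\alpha_a^2)$. Hence $\alpha_a=\bar\lambda\kappa_a'/\kappa_a=1/(\bar\lambda\alpha_a^4)$ is a constant $\alpha$ independent of $a$, and the formulas follow.
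\end{proof}

\begin{Corollary}\label{constant}
We have $\lambda\in\C^*$, and the conclusion of Proposition \ref{leading} holds for every extension of the $\eps$-adic absolute value to $\LL$.
\end{Corollary}

\begin{proof}
By Propositions \ref{finite} and \ref{leading}, the algebraic function $\lambda$ has no zero.
\end{proof}

\section{Complex collisions and rigidity}

Fix one extension of the absolute value, and compose $Z$ with the similarity which Proposition \ref{leading} provides. The two problems now have the same masses, $\lambda=1$, $|\beta|<1$ and $\bar r_a'=r_a$. Write $f\mapsto f'$ for the isomorphism $K\to K'$ which matches the variables. We have $\bar f'=f$ for $f=r_a,s_a,w_a$ and for their brackets, hence for all $f\in K$. We must show that $f'=f$.

Suppose not. Then there are a rational number $\nu>0$ and a nonzero derivation $\xi:K\to K^\alg$ such that
$$f'=f+\eps^\nu\xi(f)+\text{higher order terms}\qquad\text{for all } f\in K.$$
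A small shift in time is a formal symmetry of this form, so we have to use that $Z$ is algebraic. We do so by looking at where solutions branch.

\subsection{Binary collisions}
Let $x_0$ be a point of $M$ satisfying (G2), with $w_a\neq0$ for all $a$. Fix a pair $a$, a root $t_0$ of $\rho_a$, a small closed disc $B$ centred at $t_0$, and a path from $0$ to the boundary of $B$ which avoids the roots of all the $\rho_b$.

\begin{Lemma}\label{collision}
For $(x,\eps)$ near $(x_0,0)$, the solution of $D$ starting at $x$, continued along this path, extends over $B$ as a two-valued function with a single branch point $t_*(x,\eps)$. The function $t_*$ is holomorphic, and $t_*(x,0)$ is the root of $\rho_a$ near $t_0$. Following the path, the boundary of $B$, and the path backwards defines a map $\Theta_\eps(x)$, holomorphic in $(x,\eps)$. The map $\Theta_0$ changes the sign of $r_a$ and fixes all the other coordinates.
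\end{Lemma}

\begin{proof}
We use the classical regularization of Sundman, Sperling and Burdet \cite{Burdet}. Let $a=\{i,j\}$ and drop the index $a$. Then $\ddot q=-\gamma q/r^3+F$, where $\gamma=\eps(m_i+m_j)$ and $F$ is holomorphic in $\eps$ and in the positions near the collision. Introduce a new time $\tau$ by $dt=r\,d\tau$, and the variables
$$p=rv,\qquad \mathcal E=w/2-\gamma/r,\qquad \Lambda=wq-sv-\gamma q/r.$$
The equations become
$$\frac{dt}{d\tau}=r,\qquad \frac{dr}{d\tau}=s,\qquad \frac{ds}{d\tau}=2\mathcal Er+\gamma+r\,q\cdot F,\qquad \frac{dq}{d\tau}=p,\qquad \frac{dp}{d\tau}=2\mathcal Eq-\Lambda+r^2F,$$
$$\frac{d\mathcal E}{d\tau}=p\cdot F,\qquad \frac{d\Lambda}{d\tau}=2(p\cdot F)q-(q\cdot F)p-(q\cdot p)F.$$
The equations for the other bodies, relative to the centre of mass of the pair, do not involve the singular force and are simply multiplied by $r$. So the whole system is holomorphic at $r=0$, also in $\eps$.

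For $(x_0,0)$ we have $s=\frac12\dot\rho_a(t_0)\neq0$ at the collision. So $r$ has a simple zero in $\tau$, and $\tau\mapsto t$ is a double cover of a neighbourhood of $B$ with one nondegenerate critical point. This persists for nearby $(x,\eps)$, and the critical value $t_*$ varies holomorphically. The statements on $\Theta$ follow.
\end{proof}

\begin{Lemma}\label{times}
For every pair $a$ we have $\xi(A_a)=\xi(B_a)=0$.
\end{Lemma}

\begin{proof}
Let $\ZZ\subset X\times X\times\A^1$ be the locus of the $\LL$-point given by $K$, $K'$ and $\eps$. It is irreducible, of dimension $\dim X+1$, and invariant under $D\times D$. Near a general point $x_0$ of $X$, our Puiseux series converge. They define a branch $x'=\Psi(x,\eps)$ of $\ZZ$, holomorphic in $x$ and in a root of $\eps$, with $\Psi(x,0)=x$. Fix a root of $\rho_a$ at $x_0$. Both $t_*$ and $\Theta_\eps$ descend to $X$. We claim that
\begin{equation}\label{same}
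t_*(\Psi(x,\eps),\eps)=t_*(x,\eps).
\end{equation}

Otherwise the two branch points differ for a dense set of $(x,\eps)$. For such a point, choose a loop in $B$ which winds once around the branch point of $x'$ and not around that of $x$. Continue both solutions along the path, this loop, and the path backwards. Polynomial relations persist under continuation, so $(x,\Theta_\eps(x'),\eps)\in\ZZ$. Letting $\eps$ tend to $0$, we see that the graph of $\Theta_0$ is a component of the fibre of $\ZZ$ at $\eps=0$.

A divisor above this component in the normalization of $\ZZ$ gives another extension of the $\eps$-adic absolute value of $K(\eps)$. For this extension $\bar r_a'=-r_a$, while $\bar r_b'=r_b$ for $b\neq a$. No two distances are proportional, so this contradicts Corollary \ref{constant}. Hence \eqref{same} holds.

The coefficient of $\eps^\nu$ in \eqref{same} says that $\xi$ kills the chosen root of $\rho_a$. This applies to both roots, whose sum is $-2A_a$ and whose product is $B_a$.
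\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{rigidity}]
We have $c'^2=c^2+O(\eps^\nu)$, and $c$ commutes with everything for the first bracket. So the second formula of \eqref{brackets} gives $\beta=O(\eps^\nu)$. Let $\beta_0\in\C(T,c)^\alg$ be the coefficient of $\eps^\nu$ in $\beta$. For $f,g\in K$, the image of $\{f,g\}$ in $K'$ is $\{f',g'\}'$. At order $\eps^\nu$ this reads
$$\xi\{f,g\}=\{\xi f,g\}+\{f,\xi g\}+\beta_0(\partial f\,Sg-\partial g\,Sf).$$
Take $f=A_a$ and $g=B_a$. By Lemma \ref{times} and \eqref{pair},
$$\xi(w_a)=\tfrac32\,\beta_0\,w_a^2/\mu_a.$$
So $\xi(T)$ is a nonzero constant times $\beta_0\sum_a\kappa_aw_a^2/\mu_a$. On the other hand, $\xi(T)$ is the coefficient of $\eps^\nu$ in $(T'-\eps U')-(T-\eps U)$. This difference is $O(\eps^\nu)$ and lies in $\CC(\eps)^\alg$, so $\xi(T)\in\C(T,c)^\alg$. Lemma \ref{indep} now forces $\beta_0=0$.

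Thus $\xi$ is a derivation of the bracket, and it kills $w_a$, $A_a$ and $B_a$. It therefore kills $r_a$, $s_a$ and $\{s_a,s_b\}$ as well. These functions generate $K$, so $\xi=0$, a contradiction. Hence $f'=f$ for all $f$, and $Z$ is the diagonal.
\end{proof}

\section{Algebraic independence of generic motions}

Fix a countable algebraically closed field $k\subset\C$ containing the masses of all the problems considered. A \emph{motion} is a germ $x(t)=(q(t),r(t),v(t))$ at $t=0$ of a holomorphic solution of Newton's equations, with $n\geq3$, $d\in\{2,3\}$, positive masses and centre of mass at the origin.

\begin{Definition}
A level is very general if the value of $Hc^2$ on it is transcendental over $k$. A motion is generic if it realizes the generic type of a very general level. Two motions $x,x'$ are similar if a similarity takes $\pi(x)$ to $\pi(x')$.
\end{Definition}

Since the fibres of $\pi$ are the orbits of the orthogonal group, this agrees with the definition of similar motions in the introduction.

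\begin{Remark}
If $x(0)$ is a generic point of $M$ over $k$, then $x$ is a generic motion. So the real initial conditions of non-generic motions form a set of Lebesgue measure zero.
\end{Remark}

Indeed, the level $Y_{h,\ell}$ is then very general, and $x(0)$ is generic on it over $k(h,\ell)$. Take linearly independent regular functions on the level, defined over that field. By Corollary \ref{level}(i) their Wronskian is nonzero, so it does not vanish at $x(0)$. Hence they stay linearly independent over $\C$ along the motion.

\begin{Proposition}\label{pairs}
Let $b$ and $b'$ realize the generic types of two very general reduced levels. If $b$ and $b'$ are dependent, then a similarity takes $b$ to $b'$.
\end{Proposition}

\begin{proof}
Both types are minimal, so $b$ and $b'$ are interalgebraic. Let $(h,c)$ and $(h',c')$ be their invariants. Choose $\sigma\in\C$ transcendental over $k(h,c,h',c')$. Apply the scaling by $\sigma$ to both points, and multiply the derivation by $\sigma^{-3}$. Similarities commute with scalings, so we may now assume that $h,c$ are algebraically independent over $k$, and that $h',c'$ are too.

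Let $F\subset\C$ be an algebraically closed field of finite transcendence degree over $k$, containing these four numbers, over which the locus of $(b,b')$ is defined. There is an algebraically closed field $k_1$ between $k$ and $F$ such that both $(h,c)$ and $(h',c')$ are transcendence bases of $F/k_1$. To see this, adjoin one element at a time, using that a field is not the union of two proper subfields. Over $k_1$, the points $b$ and $b'$ are generic in $X$ and $X'$, and they are interalgebraic. So Theorem \ref{rigidity} applies to the locus of $(b,b')$ over $k_1$.
\end{proof}

\begin{Theorem}\label{main}
Let $x_1,\dots,x_s$ be generic motions, with levels $Y_1,\dots,Y_s$. The numbers of bodies, the masses and the dimensions may differ. The following are equivalent:
\begin{itemize}
\item[(i)] No two of the $x_i$ are similar.
\item[(ii)] The curve $t\mapsto(t,x_1(t),\dots,x_s(t))$ is Zariski dense in $\A^1\times Y_1\times\dots\times Y_s$.
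\end{itemize}
\end{Theorem}

\begin{proof}
Clearly (ii) implies (i). Assume (i). By Proposition \ref{pairs} the $\pi(x_i)$ are pairwise independent. By Proposition \ref{types}(i) and Fact \ref{stab}(i), they are independent. Proposition \ref{types}(iii) lets us replace $\pi(x_i)$ by $x_i$, one index at a time, so the $x_i$ are independent. Finally their joint type is orthogonal to the constants by Proposition \ref{types}(ii), while $\tp(t)$ is internal to the constants. So $(x_1,\dots,x_s)$ is independent from $t$.
\end{proof}

\begin{Corollary}
Let $x$ and $x'$ be generic motions. Suppose that one nonconstant algebraic function on the level of $x$, for instance one mutual distance, is algebraic over $\C(t,x'(t))$ when evaluated along $x$. Then $x$ and $x'$ are similar. In particular they have the same number of bodies and proportional masses.
\end{Corollary}

This is the case $s=2$ of the theorem. The next consequence says that a generic motion which is not periodic in shape satisfies no algebraic differential-difference equation, with real shifts, other than those which follow from Newton's equations and the conservation laws.

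\begin{Corollary}
Let $x$ be a real generic motion, defined for all real times, whose tuple of mutual distances is not periodic. Then for distinct real numbers $t_1,\dots,t_s$, the curve $(t,x(t+t_1),\dots,x(t+t_s))$ is Zariski dense in $\A^1\times Y^s$, where $Y$ is the level of $x$.
\end{Corollary}

\begin{proof}
The translates are generic motions. If two of them were similar, then $\alpha>0$ and $\alpha^3=1$, since the distances are positive and the total masses agree. So a nonzero shift in time would permute the distances, and a multiple of it would be a period.
\end{proof}

Finally, here are the properties called multidimensionality and trivial internal structure in \cite{J-density}, for the generic types of the $n$-body problem.

\begin{Corollary}
Let $p$ and $p'$ be the generic types of two very general reduced levels.
\begin{itemize}
\item[(i)] The types $p$ and $p'$ are nonorthogonal if and only if a similarity takes one level to the other.
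\item[(ii)] Realizations of $p$ are independent unless two of them differ by a permutation of equal masses. So if the masses are distinct, any distinct realizations of $p$ are independent.
\end{itemize}
\end{Corollary}

\begin{proof}
By Fact \ref{stab}(i), any dependence between realizations of $p$ and $p'$ is witnessed by two of them, and Proposition \ref{pairs} applies. For (ii), a similarity from a problem to itself has $\alpha^3=1$, and it multiplies the energy $h\neq0$ by $\alpha^5$. If it preserves the level, then $\alpha=1$.
\end{proof}

The transcendence of $hc^2$ was used only to extend a correspondence from one level to the whole reduced phase space. We end with two questions.

\begin{Question}
(i) Does Theorem \ref{main} hold for Zariski dense motions on all levels with $c\neq0$?

(ii) Which correspondences between reduced levels take trajectories to trajectories without preserving time? An answer should lead to a statement of Ax--Schanuel type for the $n$-body problem.
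\end{Question}

\begin{thebibliography}{99}

\bibitem{Bruns} H. Bruns, \emph{\"Uber die Integrale des Vielk\"orper-Problems}, Acta Math. 11 (1887), 25--96.

\bibitem{Burdet} C. A. Burdet, \emph{Regularization of the two body problem}, Z. Angew. Math. Phys. 18 (1967), 434--438.

\bibitem{CD} G. Casale and D. Davy, \emph{Sp\'ecialisation du groupo\"{\i}de de Galois d'un champ de vecteurs}, Ann. Inst. Fourier 72 (2022).

\bibitem{CFN} G. Casale, J. Freitag and J. Nagloo, \emph{Ax--Lindemann--Weierstrass with derivatives and the genus 0 Fuchsian groups}, Ann. of Math. 192 (2020), 721--765.

\bibitem{FS} J. Freitag and T. Scanlon, \emph{Strong minimality and the $j$-function}, J. Eur. Math. Soc. 20 (2018), 119--136.

\bibitem{Gavrilov} L. Gavrilov, \emph{Higher order Poincar\'e--Pontryagin functions and iterated path integrals}, Ann. Fac. Sci. Toulouse Math. 14 (2005), 663--682.

\bibitem{HI} E. Hrushovski and M. Itai, \emph{On model complete differential fields}, Trans. Amer. Math. Soc. 355 (2003), 4267--4296.

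\bibitem{J-Anosov} R. Jaoui, \emph{Rational factors, invariant foliations and algebraic disintegration of compact mixing Anosov flows of dimension 3}, Confluentes Math. 12 (2020), no. 2, 49--78.

\bibitem{J-density} R. Jaoui, \emph{On the density of strongly minimal algebraic vector fields}, arXiv:2301.06362.

\bibitem{JJP} R. Jaoui, L. Jimenez and A. Pillay, \emph{Relative internality and definable fibrations}, Adv. Math. 415 (2023).

\bibitem{JM} R. Jaoui and R. Moosa, \emph{Abelian reduction in differential-algebraic and bimeromorphic geometry}, arXiv:2207.07515.

\bibitem{JT} E. Julliard-Tosel, \emph{Bruns' theorem: the proof and some generalizations}, Celestial Mech. Dynam. Astronom. 76 (2000), 241--281.

\bibitem{MPC} A. J. Maciejewski, M. Przybylska and T. Combot, \emph{Non-integrability of the $n$-body problem}, J. Eur. Math. Soc. (2025), arXiv:2502.01426.

\bibitem{NP} J. Nagloo and A. Pillay, \emph{On the algebraic independence of generic Painlev\'e transcendents}, Compos. Math. 150 (2014), 668--678.

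\bibitem{Pillay-book} A. Pillay, \emph{Geometric Stability Theory}, Oxford Logic Guides 32, Oxford University Press, 1996.

\bibitem{Tsy} A. Tsygvintsev, \emph{The meromorphic non-integrability of the three-body problem}, J. Reine Angew. Math. 537 (2001), 127--149.

\bibitem{Ziglin} S. L. Ziglin, \emph{Branching of solutions and nonexistence of first integrals in Hamiltonian mechanics I}, Funct. Anal. Appl. 16 (1982), 181--189.

\end{thebibliography}

\end{document}
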